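\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\thet}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\hy}{\hat y}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\g}{\mathbf g}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathfrak D}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\init}{\operatorname{in}}

\title[Theta functions beyond affine type]{Theta functions beyond affine type:\\ canonical decompositions and Weyl groups}
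\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a canonical factorization of theta functions in every skew-symmetrizable cluster algebra with a reddening sequence, and thus in every acyclic type.
Each $\g$-vector is uniquely a sum of pairwise compatible indecomposable vectors.
Its theta function is the product of the theta functions of the wild summands and one more theta function, which accounts for the tame summands.
This last factor is an orbit sum for a finite Weyl group.
Every Dynkin type occurs, and type $A_1$ gives the Chebyshev polynomials known in affine type.
The proofs use deformations of broken lines, the Poisson bracket, and unique factorization, and they need no explicit model of the scattering diagram.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}\label{intro}
The theta functions of Gross, Hacking, Keel, and Kontsevich~\cite{GHKK} complete the cluster monomials to a canonical basis.
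Cluster monomials have a transparent multiplicative structure: each is uniquely a product of pairwise compatible cluster variables.
It is natural to ask what becomes of this structure on the rest of the basis.

Reading and Stella~\cite{RS} answered the question in acyclic affine type.
There, the scattering fan is simplicial, a theta function factors over the rays of the cone containing its $\g$-vector, and the theta functions on the one imaginary ray are Chebyshev polynomials.
For marked surfaces there is a similar answer, because Mandel and Qin~\cite{MQ} identified theta functions with the bracelets of~\cite{MSW}.
Both answers rest on explicit combinatorial models.
For a general exchange matrix no such model is available, and the walls of the scattering diagram can be dense in open regions.
Other bases give conflicting hints.
General representations of quivers~\cite{Kac} and general presentations of algebras~\cite{DF} have canonical decompositions, along which generic bases factor.
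On the other hand, Leclerc's imaginary vectors~\cite{Leclerc} show that the multiplicative structure of dual canonical bases is delicate.

In this paper, we answer the question for every skew-symmetrizable exchange matrix whose $\g$-vectors do not lie in a halfspace.
This includes every matrix with a reddening sequence, and so every acyclic matrix, wild or not.
We call two vectors compatible when the $F$-invariant, in the sense of Cao~\cite{Cao}, of their theta functions is zero.
A vector is tame if it is compatible with itself, and otherwise it is wild.
Our results, stated informally, are as follows.

\begin{itemize}
\item
\textbf{Theorem~\ref{compat thm}} characterizes compatibility by the vanishing of Poisson brackets and shows that Newton polytopes are additive on compatible vectors.
\item
\textbf{Theorem~\ref{decomp thm}} writes every integer vector uniquely as a sum of pairwise compatible indecomposable vectors.
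\item
\textbf{Theorem~\ref{factor thm}} factors every theta function along this decomposition, with one factor for each wild summand and one for the sum of the tame summands.
\item
\textbf{Theorem~\ref{weyl thm}} computes the tame factor.
It attaches a Cartan matrix of finite type to the tame summands and shows that their theta functions multiply exactly as Weyl group orbit sums do.
No Lie-theoretic structure is assumed; the Weyl group appears as a Galois group.
\item
\textbf{Corollary~\ref{prod cor}} determines when the product of two compatible theta functions is a theta function.
\item
\textbf{Example~\ref{Q ex}} shows that every Dynkin type occurs.
In particular, the affine-type product formula does not extend verbatim.
\end{itemize}

Together, these results express every theta function explicitly in terms of the theta functions of indecomposable vectors.

Several ideas in the proofs come from earlier work.
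Cheung, Magee, Mandel, and Muller~\cite{CMMM} proved theta reciprocity and valuative independence by studying taut broken lines.
We need a sharper form of their tautness argument (Lemma~\ref{taut}), and we include short proofs of the two theorems in the form we use.
Real deformations and reversals of broken lines also appear in~\cite{CMN}.
In Section~\ref{weyl sec}, we use the congruence behind Schur's multiplier theorem~\cite[Chapter~IV]{Wielandt}, a convexity argument similar to Reichstein's~\cite{Reichstein}, and Lorenz's description of multiplicative invariants of reflection groups~\cite{Lorenz}.

We fix notation in Section~\ref{back sec} and state the theorems in Section~\ref{res sec}.
Section~\ref{tools sec} develops the tools, and Section~\ref{proofs sec} applies them.

\section{Background}\label{back sec}

\subsection{Basic background}
We use the conventions of~\cite{RS}.
Let $B=[b_{ij}]$ be an exchange matrix with $d_ib_{ij}=-d_jb_{ji}$, where the $d_i^{-1}$ are positive integers with no common factor.
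Let $V$ be a real vector space with basis $(\alpha_i)$ and put $\alpha_i^\vee=d_i^{-1}\alpha_i$.
Let $Q$ be the lattice spanned by the $\alpha_i$, and let $Q^+$ consist of the nonzero vectors in $Q$ with nonnegative coordinates.
The \newword{height} of a vector in $Q$ is the sum of its coordinates.
For primitive $\beta\in Q^+$, let $\beta^\vee$ be the shortest positive multiple of $\beta$ in the lattice spanned by the $\alpha_i^\vee$.

Let $(\rho_i)$ be the basis of $V^*$ dual to $(\alpha_i^\vee)$.
It spans a lattice $P$ and a closed orthant $D$, and we write $\rho=\sum\rho_i$.
The annihilator of a subset $X$ of $V$ or $V^*$ is denoted $X^\circ$.
We view $B$ as the map $V\to V^*$ with $\br{B\alpha_j,\alpha_i^\vee}=b_{ij}$, so that $\br{B\beta,\gamma}=-\br{B\gamma,\beta}$.

We work with principal coefficients.
Let $M=P\oplus Q$ and regard $P$ as a sublattice of $M$.
For $m=(\lambda,\beta)$, write $z^m=x^\lambda y^\beta$ and $\bar m=\lambda$.
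For $\beta\in Q$, write $\hat\beta=(B\beta,\beta)$ and $\hy^\beta=z^{\hat\beta}$.
The skew-symmetric form
\[\Omega\bigl((\lambda,\beta),(\mu,\gamma)\bigr)=\br{\lambda,\gamma}-\br{\mu,\beta}+\br{B\gamma,\beta}\]
defines a Poisson bracket $\{z^m,z^n\}=\Omega(m,n)z^{m+n}$.
For $\lambda,\mu\in P$ we have
\begin{equation}\label{Omega eq}
\Omega(\lambda+\hat\beta,\mu+\hat\gamma)=\br{\lambda+B\beta,\gamma}-\br{\mu,\beta}.
\end{equation}

\subsection{Scattering diagrams and theta functions}
By \cite[Theorem~1.13]{GHKK}, the cluster scattering diagram has a representative $\D$ whose walls, with repetitions allowed, have the form $(\mathfrak d,1+\hy^{\ell\beta})$.
Here $\ell\ge1$, the \newword{normal} $\beta\in Q^+$ is primitive, and $\mathfrak d$ is a closed rational polyhedral cone spanning $\beta^\circ$.
The height of the wall is the height of $\ell\beta$, and there are finitely many walls of each height.
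The only wall with normal $\alpha_i$ is $(\alpha_i^\circ,1+\hy_i)$.
A point is \newword{generic} if it vanishes on no nonzero vector of $Q$.

A \newword{broken line} for $m\in M$ comes in from infinity carrying the monomial $z^m$.
While it carries $cz^n$, its velocity is $-\bar n$.
It avoids boundaries of walls and intersections of nonparallel walls.
When it crosses $\beta^\circ$ at a point where the product of the wall functions is $\phi$, it replaces $cz^n$ by a term of $cz^n\phi^{|\br{\bar n,\beta^\vee}|}$.
Its final monomial has the form $cz^m\hy^\gamma$, and we call $\gamma$ its \newword{degree}.
The expansion of the \newword{theta function} $\thet_m$ at a generic point $\chi$ is the sum of the final monomials of the broken lines for $m$ that end at $\chi$.
Thus $\thet_{(\lambda,\beta)}=y^\beta\thet_\lambda$, and by convention $\thet_0=1$.
Expansions at different points are related by the wall-crossing automorphisms $z^n\mapsto z^n\phi^{\pm\br{\bar n,\beta^\vee}}$ \cite[Theorem~3.5]{GHKK}, which preserve the Poisson bracket.

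Up to any given height, an expansion depends only on the signs of $\chi$ on finitely many vectors of $Q^+$.
We can therefore pass to limits.
A \newword{chart} is a finite sequence $(p_1,p_2,\ldots)$ in $V^*$ whose last entry is generic.
The expansion in this chart is the coefficientwise limit, as $\ep\to0^+$, of the expansions at $p_1+\ep p_2+\ep^2p_3+\cdots$.
The sign of $\beta\in Q^+$ in the chart is the sign of its pairing with this point for small $\ep$.
We say that the chart is \newword{at} $p_1$, and we write $(p_1,p_2,*)$ for any chart beginning with $p_1,p_2$.
Up to a given height, a chart at a point sufficiently near $p$ agrees with some chart at $p$.
The generic points of $D$ and $-D$ give the \newword{positive} and \newword{negative} charts.
When no chart is named, we mean the positive chart, and there we write $\thet_\lambda=x^\lambda F_\lambda(\hy)$.

\begin{lemma}\label{basic}
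\leavevmode
\begin{enumerate}[label=\bf\arabic*., ref=\arabic*]
\item\label{dual}
In a chart at $\bar m$, the monomial $z^m$ occurs in $\thet_{n}$ only if $n=m$.
Thus the coefficient of $\thet_m$ in a linear combination of theta functions is the coefficient of $z^m$ in such a chart.
In particular, structure constants are nonnegative.
\item\label{scale}
If $\hy^\beta$ occurs in $F_\lambda$ and $k\ge1$, then $\hy^{k\beta}$ occurs in $F_{k\lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A broken line of bounded degree with final exponent $m$, traced backwards from a point near $\bar m$, meets no wall on which it could have bent.
(See \cite[Proposition~6.4]{GHKK}.)
For the second assertion, traverse a broken line $k$ times as fast.
This is again a broken line, because wall functions have nonnegative coefficients.
\end{proof}

\subsection{The upper cluster algebra}
Let $\U$ be the upper cluster algebra of $B$ over $\CC$, with principal coefficients and with the $y_i$ inverted.
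It is a unique factorization domain~\cite{GHK,CKQ}.
It is closed under the Poisson bracket, because the bracket is log-canonical in every cluster~\cite{GSV}.

\emph{Throughout the paper, we assume that the $\g$-vectors of cluster variables do not all lie in a closed halfspace.}
This holds if $B$ has a reddening sequence, since $-D$ is then a $\g$-vector cone.
Under this assumption, each $F_\lambda$ is a polynomial and the $\thet_m$ for $m\in M$ form a basis of $\U$ \cite[Proposition~0.7]{GHKK}.
Identities among theta functions then specialize to arbitrary geometric coefficients, as explained in \cite[Section~2.6]{RSmut}.

Suppose $g=x^\nu G(\hy)\in\U$ for a nonzero polynomial $G$.
In any chart, $g$ is $x^\nu$ times a power series in $\hy$, and the exponents of that series are the \newword{degrees} of $g$ in the chart.
The terms of smallest height do not depend on the chart.
If $G(0)=1$, we say that $g$ is \newword{pointed} with \newword{$\g$-vector} $\nu$.
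A divisor of a pointed element is pointed up to a unit $cy^\beta$, and we always normalize divisors to be pointed.

\section{Main Results}\label{res sec}

\subsection{Compatibility}
For $\lambda\in P$ and $p\in V^*$, define
\[f(\lambda,p)=\max\bigl\{\br{p,\beta}:\hy^\beta\text{ occurs in }F_\lambda\bigr\}\ge0.\]
Since $\thet_{\lambda+\mu}$ occurs in $\thet_\lambda\thet_\mu$, Lemma~\ref{basic} gives $f(\lambda+\mu,p)\le f(\lambda,p)+f(\mu,p)$ and $f(k\lambda,p)=kf(\lambda,p)$.
So $f$ extends to a continuous function on $V^*\times V^*$ that is subadditive and positively homogeneous in each variable.
Define
\[I(\lambda,\mu)=f(\lambda,\mu)+f(\mu,\lambda).\]
On $P\times P$, this is Cao's $F$-invariant~\cite{Cao} of $\thet_\lambda$ and $\thet_\mu$.
We say that $\lambda$ and $\mu$ are \newword{compatible}, and write $\lambda\perp\mu$, if $I(\lambda,\mu)=0$.
A vector $\lambda$ is \newword{tame} if $\lambda\perp\lambda$ and \newword{wild} otherwise.

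\begin{theorem}\label{compat thm}
Two vectors $\lambda,\mu\in P$ are compatible if and only if $\{\thet_\lambda,\thet_{k\mu}\}=0$ for all $k\ge1$.
In that case, the Newton polytope of $F_{\lambda+\mu}$ is the Minkowski sum of those of $F_\lambda$ and $F_\mu$, and $I(\lambda+\mu,p)=I(\lambda,p)+I(\mu,p)$ for all $p\in V^*$.
\end{theorem}

\subsection{The canonical factorization}
A nonzero vector of $P$ is \newword{indecomposable} if it is not the sum of two nonzero compatible vectors of $P$.

\begin{theorem}\label{decomp thm}
Every $\lambda\in P$ is a sum of pairwise compatible indecomposable vectors, uniquely up to order.
The distinct summands are linearly independent.
\end{theorem}

We call these vectors the \newword{summands} of $\lambda$.
A tame summand may be repeated, but a wild summand cannot be.

\begin{theorem}\label{factor thm}
Let $\kappa_1,\ldots,\kappa_j$ be the wild summands of $\lambda\in P$, and let $\tau$ be the sum of the tame summands.
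Then
\[\thet_\lambda=\thet_\tau\cdot\thet_{\kappa_1}\cdots\thet_{\kappa_j}.\]
\end{theorem}

\subsection{Tame theta functions}
For $X\subseteq V^*$, let $X^\perp$ be the set of vectors compatible with every element of $X$.
A \newword{flat} is a set $X^\perp$ with $X\subset P$ finite.
We will see in Section~\ref{tools sec} that a flat $Y$ is a rational polyhedral cone, that $Y^\perp$ is a flat, and that the $\thet_m$ with $\bar m\in Y$ span a subalgebra $\U_Y$.
A flat $\sigma$ is \newword{tame} if $\sigma\subseteq\sigma^\perp$.
For example,
\[\sigma_\lambda=\lambda^\perp\cap\lambda^{\perp\perp}\]
is a tame flat for every $\lambda\in P$.
By Theorem~\ref{compat thm}, it contains all tame summands of $\lambda$.

\begin{theorem}\label{weyl thm}
Let $\sigma$ be a tame flat.
The monoid $\sigma\cap P$ is free.
Its generators can be named $\omega_1,\ldots,\omega_r,\xi_1,\ldots,\xi_l$ so that the following hold for certain $\delta_1,\ldots,\delta_r\in Q^+$.
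\begin{enumerate}[label=\bf\arabic*., ref=\arabic*]
\item\label{cartan}
We have $-B\delta_i=\sum_ja_{ji}\omega_j-\sum_kc_{ki}\xi_k$, where $[a_{ij}]$ is a Cartan matrix of finite type and the $c_{ki}$ are nonnegative integers.
\item\label{orbit}
The Weyl group $W$ of $[a_{ij}]$ acts on $\Lambda=(P\cap\Span\sigma)\oplus Q$, with the simple reflection $s_i$ sending $\omega_i$ to $\omega_i+\hat\delta_i$ and fixing $Q$ and the other generators.
The map
\[\thet_\lambda\mapsto\sum_{n\in W\lambda}z^n\qquad(\lambda\in\sigma\cap P)\]
extends to an injective homomorphism $\U_\sigma\to\CC[\Lambda]$ of $\CC[y^{\pm1}]$-algebras.
\item\label{poly}
$\U_\sigma$ is the polynomial ring over $\CC[y^{\pm1}]$ in the $\thet_{\omega_i}$ and $\thet_{\xi_k}$.
\end{enumerate}
\end{theorem}

Thus a tame theta function is a monomial in the $\thet_{\xi_k}$ times a generalized Chebyshev polynomial~\cite{HW} in the $\thet_{\omega_i}$, homogenized by the parameters $y^{\delta_i}\prod_k\thet_{\xi_k}^{c_{ki}}$.

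\begin{corollary}\label{prod cor}
Suppose $\lambda,\mu\in P$ are compatible.
Then $\thet_\lambda\thet_\mu=\thet_{\lambda+\mu}$ if and only if no connected component of the Dynkin diagram of $\sigma_{\lambda+\mu}$ contains both a summand of $\lambda$ and a summand of $\mu$.
\end{corollary}

\begin{remark}\label{affine rem}
If $\lambda$ is in a maximal $\g$-vector cone, then the expansion of $\thet_\lambda$ in that cone is $x^\lambda$.
So by Proposition~\ref{width}, vectors in a common $\g$-vector cone are compatible.
In affine type these cones are dense, so every vector is tame.
The identities \cite[Theorems~3.3--3.5]{RS} are the case of Theorem~\ref{weyl thm} where $\sigma$ is a maximal imaginary cone, $W$ has type $A_1$, and $\delta_1$ is the imaginary root.
In general, we do not claim that each $\thet_{\xi_k}$ is a cluster variable, and we give no formula for the theta function of an indecomposable vector.
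\end{remark}

\begin{example}\label{Q ex}
Let $A$ be an irreducible Cartan matrix of finite type and take the $Q$-system matrix $B=\left[\begin{smallmatrix}0&A\\-A&0\end{smallmatrix}\right]$, as in~\cite{Kedem}.
We show in Section~\ref{ex sec} that $\{(-a,a):a\ge0\}$ is a tame flat with Cartan matrix $A$.
In type $A_2$, we obtain
\[\thet_{\omega_1}^2=\thet_{2\omega_1}+2y^{\delta_1}\thet_{\omega_2}\qquad\text{and}\qquad\thet_{\omega_1}\thet_{\omega_2}=\thet_{\omega_1+\omega_2}+3y^{\delta_1+\delta_2}.\]
\end{example}

\section{Tools}\label{tools sec}

\subsection{Deforming and reversing broken lines}
Let $g=x^\nu G(\hy)\in\U$.
Write $\N^+(g)$ and $\N^-(g)$ for the convex hulls of the degrees of $g$ in the positive and negative charts, and abbreviate $\N^\pm(\thet_\lambda)$ as $\N^\pm(\lambda)$.
Let $\init_pg$ be the sum of the terms of $g$, in the positive chart, whose degrees maximize $p\in V^*$.
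Put $\init_p(y^\beta g)=y^\beta\init_pg$.

\begin{lemma}\label{extreme}
Suppose that, in some chart, every $\beta\in Q^+$ with $\br{p,\beta}>0$ is positive.
Then $p$ has the same maximum on the degrees of $g$ in that chart as on $\N^+(g)$.
In a chart $(p,\chi)$ with $\chi\in D$, the terms attaining the maximum sum to $\init_pg$.
Similarly, if every $\beta\in Q^+$ with $\br{p,\beta}<0$ is negative, then $p$ has the same infimum on the degrees of $g$ as on $\N^-(g)$.
\end{lemma}
\begin{proof}
Work up to an arbitrary height.
A segment from the positive chart to the given chart crosses only walls with $\br{p,\beta}\le0$.
Crossing such a wall, in either direction, cannot increase the maximum.
For the chart $(p,\chi)$, the walls crossed have $\br{p,\beta}<0$, so the maximal terms are unchanged.
The last assertion is symmetric.
\end{proof}

We now allow broken lines to bend by real amounts.
For primitive $\beta\in Q^+$, the \newword{capacity} of $\beta^\circ$ at a point $q$ is the sum, possibly infinite, of the integers $\ell$ over all walls $(\mathfrak d,1+\hy^{\ell\beta})$ having $q$ in their relative interior.
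A \newword{path} from $\lambda\in V^*$ to $p\in V^*$ consists of times $s_1>\cdots>s_r>0$, primitive vectors $\beta_j\in Q^+$, real numbers $a_j\ge0$, and vectors $\lambda=\lambda_0,\ldots,\lambda_r$ and $p_0,\ldots,p_r=p$, subject to three conditions for $j=1,\ldots,r$.
\begin{enumerate}[label=\rm(\roman*)]
\item
The points $p_{j-1}+s_j\lambda_{j-1}$ and $p_j+s_j\lambda_j$ are equal to one point $q_j\in\beta_j^\circ$, and $\lambda_{j-1}\notin\beta_j^\circ$.
\item
$\lambda_j=\lambda_{j-1}+B\gamma_j$, where $\gamma_j=a_j|\br{\lambda_{j-1},\beta_j^\vee}|\beta_j$.
\item
$a_j$ is at most the capacity of $\beta_j^\circ$ at $q_j$.
\end{enumerate}
The degree of the path is $\sum\gamma_j$.
Every broken line is a path, with segments $p_j+s\lambda_j$ traversed as $s$ decreases to $0$.

Let $\ep_j$ be the sign of $\br{\lambda_j,\beta_j}$.
The invertible linear map
\[T_j(v)=v+\ep_ja_j\br{v,\beta_j^\vee}B\beta_j\]
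sends $\lambda_{j-1}$ to $\lambda_j$ and $p_{j-1}$ to $p_j$, and we have $s_j=-\br{p_j,\beta_j}/\br{\lambda_j,\beta_j}$.
Thus, for fixed $\beta_j$ and $\ep_j$, the path depends continuously on $\lambda$, $p$, and the $a_j$.
It remains a path under any small change of these data that keeps each $a_j$ between $0$ and the capacity at the original point $q_j$.

\begin{lemma}\label{path}
If a path from $\lambda$ to $\chi\in p+D$ has degree $\beta$, then $\br{p,\beta}\le f(\lambda,p)$.
If $\chi=p$, then also $\br{p,\beta}\ge-f(p,\lambda)$.
\end{lemma}
\begin{proof}
By continuity, we may assume that $\lambda$ and the $a_j$ are rational.
Translating $\chi$ and $p$ together, we may also assume that $\chi$ is generic and that the path avoids all rational subspaces of codimension $2$.
The product of the wall functions at $q_j$ contains a term $\hy^{c\beta_j}$ with $c\ge a_j$.
So, for sufficiently divisible $N$, the path traversed $N$ times as fast is a broken line for $N\lambda$ of degree $N\beta$.
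Lemma~\ref{extreme} gives $\br{p,N\beta}\le f(N\lambda,p)$.

For the second assertion, exchange the roles of the $\lambda_j$ and the $p_j$, reverse their order, and replace $s_j$ by $s_j^{-1}$.
Since $p_{j-1}=p_j+s_jB\gamma_j$ and $|\br{p_j,\beta_j^\vee}|=s_j|\br{\lambda_j,\beta_j^\vee}|$, the result is a path from $p$ to $\lambda$ with the same $a_j$.
Its degree is $\beta'=\sum s_j\gamma_j$.
We compute
\[0=\sum_j\br{q_j,\gamma_j}=\br{p,\beta}+\br{\lambda,\beta'}+\sum_{i>j}s_i\br{B\gamma_i,\gamma_j}+\sum_{i<j}s_j\br{B\gamma_i,\gamma_j}.\]
The last two sums cancel, so $-\br{p,\beta}=\br{\lambda,\beta'}\le f(p,\lambda)$.
\end{proof}

Replacing $B$ by $-B$ and $V^*$ by its negative exchanges the positive and negative charts.
We use this symmetry to obtain the following form of theta reciprocity~\cite{CMMM}.

\begin{proposition}\label{width}
For $\lambda\in P$, the set $\N^-(\lambda)$ is a polytope, and the minimum of $p\in V^*$ on it is $-f(p,\lambda)$.
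Thus $I(\lambda,p)$ is the difference between the largest and smallest values of $p$ on the degrees of $\thet_\lambda$ in any chart at $p$.
\end{proposition}
\begin{proof}
Let $f^-(\lambda,p)$ be the supremum of $-p$ on $\N^-(\lambda)$.
Each degree of $\thet_\lambda$ in a chart at $p$ is the degree of broken lines ending arbitrarily near $p$.
So Lemmas~\ref{extreme} and~\ref{path} give $f^-(\lambda,p)\le f(p,\lambda)$.
Taking $p=-\rho$ shows that $\thet_\lambda$ is a Laurent polynomial in the negative chart.
So far we have used only polynomiality, so the same argument applies to $-B$.
It gives $f(p,\lambda)\le f^-(\lambda,p)$ for $p\in P$, and hence for all $p$.
The last assertion follows from Lemma~\ref{extreme}.
\end{proof}

For any nonzero $g=x^\nu G(\hy)\in\U$, we define the \newword{width}
\[I(g,p)=\max_{\beta\in\N^+(g)}\br{p,\beta}-\min_{\beta\in\N^-(g)}\br{p,\beta}.\]
By Lemma~\ref{extreme}, it can be computed in any chart at $p$, so it is nonnegative.
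We have $I(gg',p)=I(g,p)+I(g',p)$ and $I(\thet_\lambda,p)=I(\lambda,p)$.
In particular, a flat $Y$ is a rational polyhedral cone.
By subadditivity, $Y^\perp$ is then a flat, and $Y^{\perp\perp}=Y$.

If $\br{\lambda,\alpha_i^\vee}=-k<0$, then $\hy_i^k$ occurs in $F_\lambda$.
It follows that compatible vectors are \newword{sign-coherent}: they have no coordinates of strictly opposite signs.

\begin{lemma}\label{no cross}
Suppose $\lambda,\mu\in V^*$ are compatible and $s>0$.
If a wall contains $q=\mu+s\lambda$, then its normal vanishes on $\lambda$ and $\mu$.
\end{lemma}
\begin{proof}
If not, choose a wall $(\mathfrak d,1+\hy^\gamma)$ through $q$, of minimal height subject to $\br{\lambda,\gamma}\neq0$.
Let $\beta$ be its normal.
Take a small loop near $q$ that crosses $\beta^\circ$ at exactly two points, in general position.
By minimality, $\hy^\gamma$ is not a product of two or more monomials of walls through $q$.
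So consistency of $\D$ in degree $\gamma$ says that the two points lie on equally many walls with function $1+\hy^\gamma$.
Thus such walls cover a neighborhood of $q$ in $\beta^\circ$.

Fix a small $a>0$ and put $\gamma_1=a|\br{\lambda,\beta^\vee}|\beta$.
Arbitrarily near $\mu+s(\lambda+B\gamma_1)$, there are points where $\beta^\circ$ has capacity at least $1$.
Bending once at such points, we obtain paths of degree $\gamma_1$ from $\lambda$ to points arbitrarily near $\mu$.
Lemma~\ref{path} gives $\br{\mu,\beta}=0$.
But $\br{\mu,\beta}=-s\br{\lambda,\beta}\neq0$.
\end{proof}

\subsection{Extreme terms}

\begin{lemma}\label{taut}
Let $p\in V^*$ and $n\in M$, and suppose the normal of every wall containing $p$ vanishes on $\bar n$.
Then $z^n$ occurs in $\init_p\thet_m$ for at most one $m\in M$, and it occurs with coefficient $1$.
\end{lemma}
\begin{proof}
Suppose $z^n$ occurs for $m$ and for $m'$, which need not be distinct.
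Fix a generic $\chi\in D$.
By Lemma~\ref{extreme}, the coefficients in question come from the broken lines for $m$ or $m'$ with final exponent $n$ and generic endpoint $p+\ep\chi$, for small $\ep>0$.
Let the type of such a line record the $\beta_j$, the $\gamma_j$, and a wall of height at most that of $\gamma_r$ containing the last bend.
There are finitely many types, so we may assume that each type that occurs does so for arbitrarily small $\ep$.

For a fixed type, $p_j$ and $s_j$ are linear functions of the endpoint.
Write $p_j^0$ and $s_j^0$ for their values at $p$, so that $s_1^0\ge\cdots\ge s_r^0\ge0$.
If $s_r^0=0$, then the wall at the last bend contains $p$, and its normal does not vanish on $\bar n$.
This is excluded, so every $s_j^0$ is positive.

Now vary one number $a_j$, fixing $\lambda_0$, the endpoint, and the other $a_i$.
A change $\gamma$ in the degree accumulated before the $i$th bend becomes $T_i'\gamma=\gamma+\ep_ia_i\br{B\gamma,\beta_i^\vee}\beta_i$ after it.
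Skew-symmetry gives $\br{T_iv,T_i'\gamma}=\br{v,\gamma}$.
So the total degree $\beta$ satisfies
\begin{equation}\label{deriv}
\frac{\partial\br{p,\beta}}{\partial a_j}=|\br{\lambda_j,\beta_j^\vee}|\,\br{p_j^0,\beta_j}=-s_j^0\,|\br{\lambda_j,\beta_j^\vee}|\,\br{\lambda_j,\beta_j}\neq0.
\end{equation}
By Lemma~\ref{path}, $\br{p,\beta}$ cannot be increased.
Therefore, at every bend, $\br{\lambda_j,\beta_j}<0$ and $a_j$ equals the capacity.
The line thus takes the top term of a monic polynomial at every bend, and its final coefficient is $1$.

Suppose there are two such lines, and trace them backwards to the first point where they differ.
They cannot both bend there, since the bend is determined.
So one bends and the other does not.
Insert a bend with $a=0$ into the second line at this point.
The right side of~\eqref{deriv} depends only on the common part of the two lines, so it is positive.
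Increasing $a$ now contradicts Lemma~\ref{path}.
\end{proof}

The first assertion below is valuative independence~\cite{CMMM}.

\begin{proposition}\label{VI}
\leavevmode
\begin{enumerate}[label=\bf\arabic*., ref=\arabic*]
\item\label{VI1}
If $\thet_{\nu+\hat\beta}$ occurs in $g=x^\nu G(\hy)\in\U$, then $\beta+\N^\pm(\nu+B\beta)\subseteq\N^\pm(g)$.
Consequently, $I(\nu+B\beta,p)\le I(g,p)$ for all $p$.
\item\label{VI2}
Let $Y$ be a flat.
If $g$ is pointed and has width $0$ on $Y^\perp$, then every divisor of $g$ is in $\U_Y$.
In particular, $\U_Y$ is a subalgebra.
\item\label{VI3}
If $g$ divides a theta function and has $\g$-vector $\nu$, then $\N^\pm(g)=\N^\pm(\nu)$.
In particular, $I(g,p)=I(\nu,p)$, and $g=1$ if $\nu=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For generic $p$, Lemma~\ref{taut} says that the $\init_p\thet_m$ are distinct monomials.
So the extreme terms in a linear combination do not cancel.
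This proves Assertion~\ref{VI1} for $\N^+$, and the case of $\N^-$ is symmetric.
Assertion~\ref{VI2} follows, because widths are nonnegative and additive.
If $gg'=\thet_{\nu+\nu'}$, then
\[\N^\pm(\nu)+\N^\pm(\nu')\subseteq\N^\pm(g)+\N^\pm(g')=\N^\pm(\nu+\nu')\subseteq\N^\pm(\nu)+\N^\pm(\nu'),\]
by Assertion~\ref{VI1} applied to $g$, $g'$, and $\thet_\nu\thet_{\nu'}$.
Assertion~\ref{VI3} follows.
\end{proof}

\subsection{Local expansions}
For $u\in V^*$, the tangent cones at $u$ of the walls through $u$ form a consistent scattering diagram $\D_u$.
Its charts correspond to the charts at $u$.
Let $\theta_m^u$ denote its theta functions.
They satisfy Lemma~\ref{basic}.\ref{dual}, they have nonnegative coefficients, and their degrees lie in $u^\circ$.
If the normals of $\D_u$ all vanish on $\bar n$, then $\theta_n^u=z^n$ and $\theta^u_{m+n}=z^n\theta^u_m$.
For $\lambda\in P$, there is a formal expansion
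\begin{equation}\label{local eq}
\thet_\lambda=\sum_\beta c^u_\beta(\lambda)\,\theta^u_{\lambda+\hat\beta}.
\end{equation}
The same expansion holds in all charts at $u$, because the $\theta^u_m$ and $\thet_\lambda$ transform in the same way.
By Lemma~\ref{basic}.\ref{dual}, $c^u_\beta(\lambda)$ is the coefficient of $z^{\lambda+\hat\beta}$ in $\thet_\lambda$ in the charts $(u,\lambda+B\beta,*)$.
In particular, it is nonnegative.

In what follows, $N$ is a large integer, chosen so that $Nu\in P$ when $u$ is rational.

\begin{lemma}\label{local}
\leavevmode
\begin{enumerate}[label=\bf\arabic*., ref=\arabic*]
\item\label{deep}
If $u$ is rational and a height is fixed, then for large $N$, we have $\thet_{Nu}=x^{Nu}$ up to that height in every chart at $u$.
\item\label{occurs}
If $u$ is rational and $c^u_\beta(\lambda)>0$, then $\thet_{Nu+\lambda+\hat\beta}$ occurs in $\thet_{Nu}\thet_\lambda$ for large $N$.
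\item\label{tangent}
If $u$ and $\lambda$ lie in a flat $Y$ and $c^u_\beta(\lambda)>0$, then $u+\ep(\lambda+B\beta)\in Y$ for small $\ep>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A broken line for $Nu$ of bounded degree that ends near $u$ stays in a small cone around $u$.
It can bend only on walls whose normals vanish on $u$, so it has no first bend.
This is Assertion~\ref{deep}.
Up to the height of $\beta$, a chart $(u,\lambda+B\beta,*)$ agrees with a chart at $Nu+\lambda+B\beta$.
So Assertion~\ref{occurs} follows from Lemma~\ref{basic}.\ref{dual}.
For Assertion~\ref{tangent}, replace $u$ by a nearby rational point of the smallest rational subspace containing $u$.
This changes neither $c^u_\beta(\lambda)$ nor the tangent cone of $Y$.
Now use Assertion~\ref{occurs} and the fact that $\U_Y$ is a subalgebra.
\end{proof}

\begin{proposition}\label{normal}
Let $Y$ be a flat and let $g\in\U$ be pointed.
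If $g$ divides $\{\thet_\mu,g\}$ for all $\mu\in Y\cap P$, then $g$ has width $0$ on $Y$.
\end{proposition}
\begin{proof}
In each chart, write $g=x^\nu\exp(\sum a_\gamma\hy^\gamma)$.
Suppose the conclusion fails.
Then $\br{u_0,\beta}a_\beta\neq0$ for some $\beta$, some rational $u_0\in Y$, and some chart at $u_0$.
Choose these so that $\beta$ has minimal height.

For any rational $u\in Y$, consider $h=\{\thet_{Nu},g\}/g\in\U$.
By Lemma~\ref{local}.\ref{deep}, in every chart at $u$ we have
\[h=Nx^{Nu}\sum_\gamma\br{u,\gamma}a_\gamma\hy^\gamma\]
up to the height of $\beta$.
There are no terms of smaller height, so $N\br{u,\beta}a_\beta$ is the coefficient of $\thet_{Nu+\hat\beta}$ in $h$.
Thus, when $\br{u,\beta}\neq0$, the number $a_\beta$ is the same in all charts at $u$, and therefore in all charts at points near $u$.

Suppose also that $a_\beta\neq0$ at $u$.
Since $\N^\pm(h)\subseteq\N^\pm(Nu)$, Proposition~\ref{VI}.\ref{VI1} gives
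\[Nu+B\beta\in Y\qquad\text{and}\qquad f(Nu+B\beta,\rho)\le f(Nu,\rho)-\br{\rho,\beta}.\]

Now follow the ray $u_0+sB\beta$, on which the pairing with $\beta$ is a nonzero constant.
The ray could leave $Y$, or $a_\beta$ could change, only at one of finitely many rational points.
We have just shown that neither happens at the first such point, and so neither ever happens.
Thus the convex function $s\mapsto f(u_0+sB\beta,\rho)$ has slope at most $-\br{\rho,\beta}$ for all $s\ge0$.
This is impossible, because $f\ge0$.
\end{proof}

\subsection{Theta functions in a flat}
In this section, $X$ and $Y$ are flats with $X=Y^\perp$, and thus $Y=X^\perp$.
Then $\sigma=X\cap Y$ is a tame flat.
Define
\[\Gamma_Y=\{\beta\in X^\circ:B\beta\in\Span Y\}\qquad\text{and}\qquad Z_Y=\Gamma_Y^\circ\cap\Span Y.\]
We have $\Span X\cap\Span Y\subseteq Z_Y$.
Call $\beta\in\Gamma_Y$ \newword{central} if $\beta\in Y^\circ$.
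In that case $B\beta\in Z_Y$, by skew-symmetry.
A point $q\in Y$ is \newword{generic in $Y$} if every vector of $Q$ vanishing on $q$ vanishes on $Y$.

\begin{lemma}\label{in flat}
Let $\mu\in Y\cap P$ and let $q$ be generic in $Y$.
Then $\thet_\mu$ has one and the same expansion $x^\mu F^q_\mu(\hy)$ in all charts at $q$ and in all charts $(p,q,*)$ with $p\in X$.
All degrees of this expansion lie in $\Gamma_Y$.
\end{lemma}
\begin{proof}
The normals of the walls through $q$ vanish on $Y$.
So by~\eqref{local eq} and Lemma~\ref{local}.\ref{tangent}, the expansion is the same in all charts at $q$, and its exponents of $x$ lie in $\Span Y$.
Up to any height, we can go from $(q,p,*)$ to $(p,q,*)$ crossing only walls that meet the open segment from $q$ to $p$.
By Lemma~\ref{no cross}, their normals vanish on $q$, and hence on $Y$.
So they do not change the expansion.
Since $I(\mu,p)=0$, Proposition~\ref{width} shows that the degrees lie in $p^\circ$.
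\end{proof}

The next lemma says that any non-central term can be removed by moving $q$.

\begin{lemma}\label{vanish}
Let $\nu\in\Span Y$ and fix a height $h$.
There is a point $q$, generic in $Y$, with the following property.
If $\mu\in Y\cap P$, and $\hy^\beta$ occurs in $F^q_\mu$ with $\beta$ of height at most $h$, and $\mu+B\beta\in\nu+Z_Y$, then $\beta$ is central.
\end{lemma}
\begin{proof}
We work up to height $h$ throughout.

\smallskip\noindent
\textbf{Case 1.} \textit{$\nu\in Y+Z_Y$.}
We may assume $\nu\in Y$.
Let $O$ be the set of $u\in Y$ such that $\br{u,\gamma}\neq0$ and $\br{u,\gamma}\br{\nu,\gamma}\ge0$ for all non-central $\gamma\in\Gamma_Y\cap Q^+$ of height at most $h$.
This set is nonempty and open in $Y$.
We show, by induction on the height of $\beta$, that every $q\in O$ generic in $Y$ has the stated property.
The case $\beta=0$ is trivial.

Let $v=\mu+B\beta$.
The function $s\mapsto c^{q+sv}_\beta(\mu)$ is a right-continuous step function of $s\ge0$.
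It is positive at $0$, and by Lemma~\ref{basic}.\ref{dual} it is zero for large $s$.
Let $u=q+sv$ be the first point where it is zero.
Lemma~\ref{local}.\ref{tangent} shows that the ray stays in $Y$ until it reaches $u$.
Since $v\in\nu+Z_Y$, we have $u\in O$.

The degree $\beta$ occurs in the charts $(u,-v,*)$, but $c^u_\beta(\mu)=0$.
So~\eqref{local eq} gives $\beta=\beta_1+\beta_2$ with $c^u_{\beta_1}(\mu)>0$ and $\beta_2\in Q^+\cap u^\circ$.
By positivity, $\hy^{\beta_1}$ occurs in $F^{q'}_\mu$ for all $q'$ generic in $Y$ and near $u$.
Thus $\beta_1$ and $\beta_2$ lie in $\Gamma_Y$.
Since $u\in O$, the vector $\beta_2$ is central.
Hence $\mu+B\beta_1\in\nu+Z_Y$, and $\beta_1$ is central by induction.

\smallskip\noindent
\textbf{Case 2.} \textit{$\nu\notin Y+Z_Y$.}
There is a vector $\gamma\in\Gamma_Y$ that is negative on $\nu$, is nonnegative on $Y$, and defines a facet of $Y+Z_Y$.
Let $F=Y\cap\gamma^\circ$.
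Then $B\gamma\in\gamma^\circ\cap\Span Y=\Span F+Z_Y$.
Take $u$ generic in $F$, and take $q$ generic in $Y$ and near $u$.
As in Case~1, every degree of $F^q_\mu$ has the form $\beta=\beta_1+\beta_2$ with $c^u_{\beta_1}(\mu)>0$ and $\beta_2\in\Gamma_Y\cap F^\circ$.
Lemma~\ref{local}.\ref{tangent} gives $\br{\mu+B\beta_1,\gamma}\ge0$, while $\br{B\beta_2,\gamma}=-\br{B\gamma,\beta_2}=0$.
So $\mu+B\beta$ is never in $\nu+Z_Y$.
\end{proof}

\begin{proposition}\label{ratio}
Suppose $\mu,\mu'\in Y\cap P$ and $\mu'-\mu\in Z_Y$.
Write $\thet_{\mu'}/\thet_\mu=g'/g$ in lowest terms.
Then every divisor of $g$ or $g'$ has its $\g$-vector in $\sigma$.
Consequently, $Z_Y=\Span\sigma$.
\end{proposition}
\begin{proof}
For $q$ generic in $Y$, write $F^q_{\mu'}=F^q_\mu\cdot\sum e^q_\gamma\hy^\gamma$, where $\gamma$ runs over $\Gamma_Y$.
We claim that $e^q_\gamma=0$ unless $\gamma$ is central.
If not, choose a non-central $\beta$ of minimal height such that $e^q_\beta\neq0$ for some $q$.
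Choose $\lambda\in Y\cap P$ with $\br{\lambda,\beta}\neq0$.
By~\eqref{Omega eq}, a monomial $x^{\mu'-\mu}\hy^\gamma$ with $\gamma$ central Poisson commutes with every term of $x^\lambda F_\lambda^q$.
So $\{\thet_\lambda,g'/g\}$ has no terms of height less than that of $\beta$, and its coefficient in degree $\beta$ is $\br{\lambda,\beta}e^q_\beta$.
Terms of smallest height do not depend on the chart, so $e^q_\beta\neq0$ for \emph{every} $q$.

Now take $q$ from Lemma~\ref{vanish}, with $\nu=\mu+B\beta$.
Then $\hy^\beta$ does not occur in $F^q_{\mu'}$, and $\hy^{\beta-\gamma}$ does not occur in $F^q_\mu$ for any central $\gamma$.
Comparing coefficients of $\hy^\beta$ gives $e^q_\beta=0$.
This contradiction proves the claim.

It follows that $\{\thet_\lambda,g'/g\}=0$ for all $\lambda\in Y\cap P$.
Since $g$ and $g'$ are coprime, both satisfy the hypothesis of Proposition~\ref{normal}.
So they have width $0$ on $Y$.
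They also have width $0$ on $X$, because they divide $\thet_\mu$ and $\thet_{\mu'}$.
Proposition~\ref{VI}.\ref{VI2} gives the first assertion, and in particular $\mu'-\mu\in\Span\sigma$.
Such differences span $Z_Y$.
\end{proof}

\begin{proposition}\label{coset}
Let $\lambda\in X\cap P$ and $\mu\in Y\cap P$.
Then $\{\thet_\lambda,\thet_\mu\}=0$.
If $\thet_{\lambda+\mu+\hat\beta}$ occurs in $\thet_\lambda\thet_\mu$, then $\beta\in X^\circ\cap Y^\circ$ and $B\beta\in\Span\sigma$.
\end{proposition}
\begin{proof}
Let $p$ be generic in $X$ and let $q$ be generic in $Y$.
By Lemma~\ref{in flat}, the two expansions in a chart $(p,q,*)$ are $x^\lambda F^p_\lambda$ and $x^\mu F^q_\mu$.
They Poisson commute term by term, by~\eqref{Omega eq}.
By positivity, $\beta=\beta_X+\beta_Y$ for some degree $\beta_X$ of $F^p_\lambda$ and some degree $\beta_Y$ of $F^q_\mu$.
This holds for all $p$ and $q$.
Moreover, $B\beta$ determines $B\beta_X$ and $B\beta_Y$ modulo $\Span X\cap\Span Y\subseteq Z_X\cap Z_Y$.
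So Lemma~\ref{vanish}, applied to both flats, lets us choose $p$ and $q$ so that $\beta_X$ and $\beta_Y$ are central.
Now apply Proposition~\ref{ratio} to both flats.
\end{proof}

\section{Proofs}\label{proofs sec}
In Sections~\ref{weyl sec} and~\ref{split sec}, we fix a tame flat $\sigma$ and a point $p\in P$ in its relative interior.
We write $K=\sigma^\perp$ and $C=(\sigma\cap P)\oplus Q\subseteq\Lambda$.
By sign-coherence, $\sigma$ lies in an orthant.

\subsection{Proof of Theorem~\ref{weyl thm}}\label{weyl sec}
We argue in four steps.

\smallskip\noindent
\textbf{Step 1.} \textit{Embedding in a torus.}
For $\lambda\in\sigma$ and small $\ep>0$, the vectors $\lambda$ and $p-\ep\lambda$ are compatible.
So by Lemma~\ref{no cross}, the normals of the walls through $p$ vanish on $\sigma$.
By~\eqref{local eq} and Lemma~\ref{local}.\ref{tangent}, each $\thet_m$ with $m\in C$ has the same expansion $t_m$ in all charts at $p$, with exponents in $\Lambda$.
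By Lemma~\ref{in flat}, applied near $p$, its degrees lie in $K^\circ\subseteq p^\circ$.
Thus $t_m=\init_p\thet_m$ is a Laurent polynomial.

The map $\thet_m\mapsto t_m$ is an isomorphism from $\U_\sigma$ to a subalgebra $R$ of $\CC[\Lambda]$.
By Lemma~\ref{taut},
\[t_m=\sum_{n\in O(m)}z^n\]
for pairwise disjoint finite sets $O(m)$ with $m\in O(m)$.
Hence $O(m)\cap C=\{m\}$, and every element of $R$ has constant coefficients on each $O(m)$.
By positivity, the union $S$ of the $O(m)$ is closed under addition.

\smallskip\noindent
\textbf{Step 2.} \textit{The sets $O(m)$ are orbits.}
If $k$ is prime, then $t_m^k\equiv\sum_{n\in O(m)}z^{kn}$ modulo $k$.
The coefficients of $t_m^k$ are constant on $O(km)$, which contains $km$.
So $O(km)\subseteq kO(m)$, and Lemma~\ref{basic}.\ref{scale} gives the reverse inclusion.
Therefore $O(km)=kO(m)$ for all $k\ge1$.
In other words, $t_{km}$ is the $k$th power sum of the monomials of $t_m$.
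By Newton's identities, the polynomial $\prod_{n\in O(m)}(T-z^n)$ has coefficients in $R$.

Since $C$ generates $\Lambda$, the field $\CC(\Lambda)$ is the splitting field of finitely many of these polynomials over the fraction field of $R$.
Let $W$ be the Galois group.
It permutes the monomials of each $t_m$.
So it acts faithfully and linearly on $\Lambda$, fixing $Q$ and preserving each $O(m)$.

To see that $O(m)$ is a single orbit, it is enough to show that every orbit in $S$ meets $C$.
Choose a total order on the group $\Lambda$ refining the height of the $Q$-component.
Then $m$ is the smallest element of $O(m)$, so the smallest exponent of any nonzero element of $R$ lies in $C$.
Suppose $n\in S$ is the smallest element of its orbit.
Since $R[z^n]$ is a finite $R$-module, there is a nonzero $a\in R$ such that $a\sum_{w\in W}z^{kwn}\in R$ for all $k\ge0$.
If $m$ is the smallest exponent of $a$, then $m+kn\in C$ for all $k$.
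Since $\sigma$ is closed, $n\in C$.

\smallskip\noindent
\textbf{Step 3.} \textit{$W$ is a reflection group.}
Write $C_\RR$ for the real cone spanned by $C$.
Since $S=WC$ is closed under addition, $S_\RR=WC_\RR$ is convex.
Since each orbit meets $C$ at most once, $w$ fixes the rational cone $C_\RR\cap wC_\RR$ pointwise.
So the cones $wC_\RR$ have disjoint interiors, and two of them that meet in codimension $1$ differ by a reflection.
By following general line segments in $S_\RR$, we see that reflections generate $W$.

Each $m\in C$ is the unique element of smallest height in its orbit.
It follows that $C$ is the intersection of $S$ with a closed chamber of $W$.
Let $\ell_1,\ldots,\ell_r$ be the primitive integral functionals on $\Lambda$ that define this chamber, and let $s_1,\ldots,s_r$ be the corresponding reflections.
The cone $S_\RR$ has a $W$-fixed interior point, so each $\ell_i$ defines a facet of $C_\RR$.

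\smallskip\noindent
\textbf{Step 4.} \textit{Freeness.}
Choose $\varpi_i\in\Lambda\otimes\mathbb Q$ with $\ell_j(\varpi_i)$ equal to $1$ for $j=i$ and $0$ otherwise.
For $m\in C$, the vector $m_0=m-\sum\ell_i(m)\varpi_i$ is fixed by $W$.
Following~\cite{Lorenz}, put
\[G_m=z^{m_0}\prod_i\Bigl(\sum_{n\in W\varpi_i}z^n\Bigr)^{\ell_i(m)}.\]
The vectors $w\varpi_i-\varpi_i$ lie in $\Lambda$, because the $\ell_i$ are primitive.
So the exponents of $G_m$ lie in $\Lambda$ and in the convex hull of $Wm$, and hence in $S$.
Thus $G_m$ is $t_m$ plus a combination of orbit sums $t_n$ with strictly smaller convex hulls.
So the $G_m$ form a basis of $R$.
Since $G_mG_n=G_{m+n}$, this basis identifies $R$ with the monoid algebra $\CC[C]$.

For $\lambda\in\sigma\cap P$, view $G_\lambda$ as an element of $\U_\sigma$.
It is pointed, and it is a combination of functions $\thet_{\lambda+\hat\beta}$ with $\lambda+B\beta\in\sigma$ and $\beta\in K^\circ$.
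So it has width $0$ on $K$.
By Proposition~\ref{VI}.\ref{VI2}, every factorization of $G_\lambda$ in $\U$ takes place in $\U_\sigma\cong\CC[C]$.
Hence the minimal generators $\lambda$ of the monoid $\sigma\cap P$ give pairwise non-associate primes $G_\lambda$ of $\U$.
By unique factorization, $\sigma\cap P$ is free.

Each $\ell_i$ is therefore the coordinate function of one generator, which we call $\omega_i$.
The other generators $\xi_k$ are fixed by $W$.
Since $s_i\omega_i\in O(\omega_i)\setminus\{\omega_i\}$, we have $s_i\omega_i=\omega_i+\hat\delta_i$ with $\delta_i\in Q^+$.
The integers $a_{ji}=-\ell_j(\hat\delta_i)$ pair the simple roots and co-roots of a finite reflection group, so they form a Cartan matrix of finite type.
The vector $\omega_i+s_i\omega_i$ lies in $S$ and in the chamber, hence in $C$.
This gives $c_{ki}\ge0$.
Assertions~\ref{cartan} and~\ref{orbit} are proved, and taking $\varpi_i=\omega_i$ gives Assertion~\ref{poly}.
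\qed

\subsection{Splitting off a tame flat}\label{split sec}
Call $\kappa\in K\cap P$ \newword{$\sigma$-reduced} if no prime factor of $\thet_\kappa$ has its $\g$-vector in $\sigma$.

\begin{proposition}\label{split}
Every $\lambda\in K\cap P$ is uniquely $\kappa+\tau$ with $\kappa$ $\sigma$-reduced and $\tau\in\sigma\cap P$.
The vector $\kappa$ depends only on the coset $\lambda+\Span\sigma$, and $\thet_\lambda=\thet_\kappa\thet_\tau$.
\end{proposition}
\begin{proof}
Write $\thet_\lambda=ga$, where $a$ is the product of the prime factors with $\g$-vectors in $\sigma$.
By Proposition~\ref{VI}, $a\in\U_\sigma$ and the $\g$-vector $\kappa$ of $g$ lies in $K$.
By Proposition~\ref{ratio} with $Y=K$, the factor $g$ depends only on $\lambda+\Span\sigma$.
In particular, $g$ divides $\thet_\kappa$, so $g=\thet_\kappa$ by Proposition~\ref{VI}.\ref{VI3}.
This proves all but the product formula.
It also shows that $\thet_{\kappa+\tau}=\thet_\kappa a_\tau$ with $a_\tau\in\U_\sigma$, for every $\tau\in\sigma\cap P$.

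To see that $a_\tau=\thet_\tau$, we work in a chart $(p,\chi)$ with $\chi\in D$.
There $\U_\sigma$ becomes $R$, and for $\mu\in K\cap P$, the function $\thet_\mu$ becomes the Laurent polynomial $\init_p\thet_\mu$.
By Lemma~\ref{local}.\ref{occurs} and Proposition~\ref{coset}, $c^p_\beta(\mu)>0$ implies $\beta\in K^\circ$ and $\hat\beta\in\Lambda$.
So~\eqref{local eq} reads
\[\thet_\mu=\theta^p_\mu\,e_\mu,\qquad\text{where }e_\mu=\sum_\beta c^p_\beta(\mu)\hy^\beta\in\CC[\Lambda].\]
Since $\thet_{\kappa+\tau}$ occurs in $\thet_\kappa\thet_\tau$, positivity gives the coefficientwise inequalities
\begin{equation}\label{sandwich}
0\le x^\tau e_{\kappa+\tau}=e_\kappa a_\tau\le e_\kappa t_\tau.
\end{equation}
If $e_\kappa=1$, then~\eqref{sandwich} and $W$-invariance force $a_\tau=t_\tau$.
So it remains to prove that $e_\kappa=1$.

We first show that, for every $\sigma$-reduced $\kappa$, the polynomial $e=e_\kappa$ divides the Vandermonde determinant $\Delta$ of the distinct monomials $z^{wp}$ for $w\in W$.
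Take $\tau=Np$ with $N$ large.
By~\eqref{sandwich}, $ea_\tau=\sum_wz^{Nwp}c_w$, where each $c_w$ is supported within the support of $e$.
For $\beta$ of bounded height, a chart $(p,\kappa+Np+B\beta,*)$ agrees up to that height with a chart at $\kappa+Np+B\beta$.
So Lemma~\ref{basic}.\ref{dual} gives $c_1=1$.
Since $a_\tau$ is invariant, we have $w(e)\cdot ea_\tau=e\cdot w(ea_\tau)$.
Comparing the terms with exponents near $Nwp$ gives $c_w=e/w(e)$, which is independent of $N$.
Thus $e$ divides $\sum_wz^{Nwp}c_w$ for $|W|$ consecutive values of $N$.
Since $c_1=1$, Cramer's rule shows that $e$ divides $\Delta$.

Now let $b=\prod_{w\in W}w(e_\kappa)$, and expand a large power of $\thet_\kappa$ as a finite sum $\thet_\kappa^N=\sum\thet_\mu b_\mu$, with $\mu$ $\sigma$-reduced and $b_\mu\in R$.
Expanding instead in the $\theta^p_m$ and comparing coefficients, we see that $e_\kappa^N$ divides $e_\mu b_\mu$ in $\CC[\Lambda]$.
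Hence $e_\kappa^N$ divides $\Delta b_\mu$.
Since $\Delta$ is fixed and the $b_\mu$ are invariant, $b$ divides every $b_\mu$ in $\CC[\Lambda]^W$ once $N$ is large enough.

Let $\xi=\sum\xi_k$.
Then $\CC[\Lambda]^W=R[x^{-\xi}]$.
So for suitable $j$ and $k$, the element $b'=x^{j\xi}b$ lies in $R$ and divides $\thet_\kappa^N\thet_\xi^k$ in $\U$.
The exponents of $b$ differ by vectors $\hat\beta$ with $\beta\in K^\circ$, because this holds for $e_\kappa$ and because each $\delta_i$ is in $K^\circ$.
So $b'$ has width $0$ on $K$, and its prime factors lie in $\U_\sigma$.
None of them divides $\thet_\kappa$, so $b'$ divides $\thet_\xi^k$, with quotient in $\U_\sigma$.
Thus $b$ divides a monomial in $\CC[\Lambda]$, and $e_\kappa=1$.
\end{proof}

\begin{proposition}\label{reduced prod}
Let $Y$ be a flat, let $X=Y^\perp$, and let $\sigma=X\cap Y$.
If $\lambda\in X\cap P$ and $\mu\in Y\cap P$ are $\sigma$-reduced, then $\lambda+\mu$ is $\sigma$-reduced and $\thet_\lambda\thet_\mu=\thet_{\lambda+\mu}$.
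\end{proposition}
\begin{proof}
Write $\lambda+\mu=\kappa+\tau$ as in Proposition~\ref{split}.
The product $\thet_\lambda\thet_\mu$ lies in $\U_K$.
By Propositions~\ref{coset} and~\ref{split}, it equals $\thet_\kappa a$, where $a\in\U_\sigma$ is a combination of functions $\thet_{\tau+\hat\beta}$ with $\beta\in X^\circ\cap Y^\circ$.
So $a$ has width $0$ on $X$ and on $Y$, and its prime factors have $\g$-vectors in $\sigma$.
No such prime divides $\thet_\lambda$ or $\thet_\mu$.
Thus $a=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{compat thm}}
If $\lambda\perp\mu$, then the brackets vanish by Proposition~\ref{coset} with $X=\mu^\perp$ and $Y=X^\perp$.
Conversely, write $\thet_\lambda=x^\lambda\sum c_\beta\hy^\beta$ in a chart at $\mu$.
By Lemma~\ref{local}.\ref{deep}, $\{\thet_{N\mu},\thet_\lambda\}$ equals $Nx^{N\mu+\lambda}\sum\br{\mu,\beta}c_\beta\hy^\beta$ up to any given height, for large $N$.
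If these brackets vanish, then $I(\lambda,\mu)=0$ by Proposition~\ref{width}.

It remains to show that $\N^\pm(\lambda+\mu)=\N^\pm(\lambda)+\N^\pm(\mu)$ when $\lambda\perp\mu$.
Put $\sigma=X\cap Y$, and write $\lambda=\kappa+\tau$ and $\mu=\kappa'+\tau'$ as in Proposition~\ref{split}.
By Proposition~\ref{VI}.\ref{VI2}, $\kappa\in X$ and $\kappa'\in Y$.
Propositions~\ref{split} and~\ref{reduced prod} now give $\thet_{\lambda+\mu}=\thet_\kappa\thet_{\kappa'}\thet_{\tau+\tau'}$.
So it is enough to prove additivity on $\sigma\cap P$.

Fix $u\in P$, and let $\deg g$ be the maximum of $\Omega(u,\,\cdot\,)$ on the exponents of $g\in\U$ in the positive chart.
Then $-\deg$ is a valuation, and $\deg\thet_\tau=f(\tau,u)$.
Extend this valuation from $\U_\sigma\cong R$ to $\CC(\Lambda)$.
The $t_{k\tau}$ are the power sums of the monomials of $t_\tau$, so Newton's identities give
\[\max_{w\in W}\deg z^{w\tau}=\max_{k\ge1}\tfrac1k\deg t_{k\tau}=f(\tau,u).\]
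The maximum of a linear function over the orbit of $\tau$ is a linear function of $\tau$ on each closed chamber of $W$.
So $f(\,\cdot\,,u)$ is linear on $\sigma$, and $\N^+$ is additive there.
The same argument in the negative chart applies to $\N^-$.
\qed

\subsection{Proof of Theorems~\ref{decomp thm} and~\ref{factor thm}}
By Theorem~\ref{compat thm}, a vector is compatible with a sum of pairwise compatible vectors of $P$ if and only if it is compatible with each of them.
By sign-coherence, the $\ell^1$-norm is additive on such sums.
So decompositions exist, by induction on the norm.

Consider any decomposition of $\lambda$, with wild summands $\kappa_1,\ldots,\kappa_j$ and with tame summands adding up to $\tau$.
If $\sigma$ is any tame flat with $\kappa_i\in\sigma^\perp$, then $\kappa_i$ is $\sigma$-reduced.
Otherwise Proposition~\ref{split} would show that $\kappa_i$ is tame or decomposable.

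We claim that $\thet_{\kappa_1+\cdots+\kappa_j}=\thet_{\kappa_1}\cdots\thet_{\kappa_j}$.
Let $\mu=\kappa_2+\cdots+\kappa_j$, and put $X=\mu^\perp$, $Y=X^\perp$, and $\sigma=X\cap Y$.
Every $\kappa_i$ lies in $\sigma^\perp$ and so is $\sigma$-reduced.
By induction, $\thet_\mu=\thet_{\kappa_2}\cdots\thet_{\kappa_j}$, so $\mu$ is $\sigma$-reduced.
Proposition~\ref{reduced prod} proves the claim.

Now take $\sigma=\sigma_\lambda$, which does not depend on the decomposition.
All summands lie in $\sigma^\perp$, and the tame ones lie in $\sigma$.
By the claim, $\kappa=\sum\kappa_i$ is $\sigma$-reduced.
So $\lambda=\kappa+\tau$ is the splitting of Proposition~\ref{split}.
This gives the formula of Theorem~\ref{factor thm} and shows that $\lambda$ determines $\kappa$ and $\tau$.
The tame summands, being indecomposable, are generators of the free monoid $\sigma\cap P$.
So $\tau$ determines them.

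Suppose $\kappa'_1,\ldots,\kappa'_{j'}$ are the wild summands of another decomposition.
Then $\prod\thet_{\kappa_i}=\prod\thet_{\kappa'_k}$, so $\thet_{\kappa_1}=\prod g_k$ for some $g_k$ dividing $\thet_{\kappa'_k}$.
By Proposition~\ref{VI}, the $\g$-vector of $g_k$ lies in $(\kappa'_k)^{\perp\perp}$.
These $\g$-vectors are therefore pairwise compatible.
Since $\kappa_1$ is indecomposable, only one of them is nonzero.
So by Proposition~\ref{VI}.\ref{VI3}, $\thet_{\kappa_1}$ divides a single $\thet_{\kappa'_k}$.
Similarly, $\thet_{\kappa'_k}$ divides some $\thet_{\kappa_i}$, and then $\kappa_1\in\kappa_i^{\perp\perp}$.
If $i\neq1$, this would make $\kappa_1$ tame.
So $i=1$ and $\kappa_1=\kappa'_k$.
The same applies to every wild summand, and uniqueness follows.

Finally, write an integer relation among the distinct summands as an equality of two nonnegative combinations with disjoint supports.
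Applying $I(\,\cdot\,,\kappa_i)$ to both sides and using Theorem~\ref{compat thm}, we see that $\kappa_i$ does not appear.
So the relation involves only generators of $\sigma\cap P$, and it is trivial.
\qed

\subsection{Proof of Corollary~\ref{prod cor} and details of Example~\ref{Q ex}}\label{ex sec}
Suppose $\lambda\perp\mu$, and let $\tau$ and $\tau'$ be the sums of their tame summands.
The summands of $\lambda+\mu$ are those of $\lambda$ together with those of $\mu$.
So by Theorems~\ref{factor thm} and~\ref{weyl thm}, $\thet_\lambda\thet_\mu=\thet_{\lambda+\mu}$ if and only if $t_\tau t_{\tau'}=t_{\tau+\tau'}$.
This holds when each irreducible factor of $W$ fixes $\tau$ or $\tau'$.
Otherwise, let $w$ be the longest element of a factor that moves both.
In a $W$-invariant Euclidean norm, $\tau+w\tau'$ is strictly shorter than $\tau+\tau'$.
So it is an exponent of $t_\tau t_{\tau'}$ outside the orbit of $\tau+\tau'$.
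\qed

\smallskip

For Example~\ref{Q ex}, index the two blocks of $B$ by $i$ and $i'$, and write vectors of $V^*$ in coordinates as $(u,u')$.
Mutating at all indices of one block changes $B$ to $-B$, and swapping the blocks restores $B$.
These operations act on $V^*$ by mutation maps, which preserve the $\g$-vector fan.

Mutate the two blocks alternately, starting with the unprimed block.
As long as the mutated coordinates are nonnegative, each mutation acts as a simple reflection for the bipartite double cover of the Dynkin diagram of $A$.
This cover consists of two copies of the diagram.
After as many steps as the Coxeter number, we have applied the longest element, and $\rho$ has become $-\rho$.
So $B$ satisfies our standing assumption.

Mutating the primed block and swapping sends $(u,u')$ to $(-u',u+2u')$ when $u'\ge0$.
So for each $k\ge0$, the vectors $(-ka,(k+1)a)$ with $a\ge0$ lie in one $\g$-vector cone.
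By continuity of $I$, the vectors in $\sigma=\{(-a,a):a\ge0\}$ are pairwise compatible.

Put $\omega_i=\rho_{i'}-\rho_i$ and $\gamma_i=\alpha_i+\alpha_{i'}$.
Setting $\hy_j=0$ for $j\notin\{i,i'\}$ turns $F_{\omega_i}$ into the Kronecker polynomial $1+\hy_i+\hy_i\hy_{i'}$.
In the negative chart, we obtain $1+\hy_{i'}+\hy_i\hy_{i'}$ instead.
So $\gamma_i\in\N^+(\omega_i)\cap\N^-(\omega_i)$, and every vector of $\sigma^\perp$ vanishes on every $\gamma_i$.
With sign-coherence, this gives $\sigma^\perp=\sigma$, so $\sigma$ is a tame flat.

The vector $\gamma_i$ is a degree of $t_{\omega_i}$, so $\omega_i$ is not fixed by $W$.
Every nonzero degree of $t_{\omega_i}$ is at least $\delta_i$ coordinatewise, and $\delta_i\in\sigma^\circ$.
Hence $\delta_i=\gamma_i$.
Finally, $-B\gamma_i=\sum_jA_{ji}\omega_j$, so the Cartan matrix of $\sigma$ is $A$.

\end{document}
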